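\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{On the Stability of Incommensurate mKdV and KdV Lattice Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study finite-gap solutions of the negative modified Korteweg--de Vries (mKdV) and KdV equations, of arbitrary genus and amplitude, under smooth quasi-periodic perturbations. We prove that they are orbitally stable, uniformly on the whole line and for all time, if and only if the frequency vector of the perturbation is Diophantine. In the stable case the only lasting effect of order one comes from a small shift of the time frequencies. In particular, the incommensurate $\sn\cdot\sn$ lattice of the negative mKdV equation is stable exactly when the ratio of its two periods is not a Liouville number.
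\end{abstract}

\section{Introduction}

The KdV and mKdV equations describe weakly nonlinear waves in shallow water, plasmas and anharmonic chains. Both have multiphase, or finite-gap, solutions \cite{GH}. The wavelengths of the phases are generally incommensurate, so a typical multiphase wave is quasi-periodic in space.

Kevrekidis, Khare, Saxena and Herring \cite{KKSH} constructed two-phase mKdV lattices from products of Jacobi functions. They imposed a commensurability condition to make the lattices periodic. Their simulations indicated that the $\sn\cdot\sn$ lattice of the negative (defocusing) equation is stable, and they drew the same conclusion for its KdV image under the Miura map \cite{Miura}.

For periodic waves and periodic perturbations there is a rigorous theory \cite{McKean,KP,ND,DN}. In particular, Nivala and Deconinck \cite{ND} treated periodic finite-gap KdV solutions under subharmonic perturbations. Bukieda and de Rijk \cite{BdR} recently proved that cnoidal waves are stable under localized perturbations, up to a phase that depends on $x$. For quasi-periodic data, bounded global solutions are known for small analytic perturbations of zero with Diophantine frequencies \cite{DG,BDGL,LL}, and under spectral hypotheses on the data \cite{BDGL,EVY,LL}. Wang \cite{Wang} obtains global KdV solutions for all smooth bounded data, with bounds that grow polynomially in time. We know of no earlier theorem on the nonlinear stability of a nonconstant wave of either equation under quasi-periodic perturbations.

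Our purpose is to remove the commensurability condition, from the wave and from the perturbation, and to give a necessary and sufficient condition for stability. The proof uses a finitely differentiable form of Eliasson's reduction scheme \cite{Eliasson} (compare \cite{CCYZ}), Kotani theory \cite{Kotani}, and finite-gap approximation as in \cite{Craig,SY,BDGL}. To these we add a phase estimate that is uniform in the number of gaps and needs no separation between them, and a mechanism for instability.

Section 2 states the criterion and applies it to the lattice. Sections 3 and 4 prove stability and instability for KdV. Section 5 transfers both to mKdV, and Sec.~6 concludes.

\section{Lattice Solutions of the Negative mKdV Equation}

The two equations, for real fields, are
\begin{equation}\label{eqs}
u_t-6u^2u_x+u_{xxx}=0,\qquad q_t-6qq_x+q_{xxx}=0 .
\end{equation}
The Miura map $q=u^2+u_x$ takes the first to the second, whose Lax pair is
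\begin{equation}\label{lax}
\psi_{xx}=(q-z)\psi,\qquad \psi_t=(2q+4z)\psi_x-q_x\psi .
\end{equation}
Bounded KdV solutions are determined by their initial data \cite{CKV}. We write $\T=\R/2\pi\Z$, and $C^r$ denotes the uniform norm of $r$ derivatives.

\subsection{Finite-gap solutions and the criterion}

We recall the classical theory \cite{GH,SY}. Let
\[
\Sigma=[E_0,\infty)\setminus\bigcup_{j=1}^g(E_j^-,E_j^+),\qquad g\ge1,
\]
have open gaps and nondegenerate bands. The finite-gap KdV solutions with spectrum $\Sigma$ are parametrized by divisors $(\mu_j,\sigma_j)$. Here $\mu_j\in[E_j^-,E_j^+]$ and $\sigma_j=\pm1$, with the two signs identified at the endpoints. The trace formula is
\begin{equation}\label{trace}
q=E_0+\sum_j(E_j^-+E_j^+-2\mu_j).
\end{equation}
Let $W_j(z)$ be the harmonic measure of $\Sigma\cap[E_j^+,\infty)$ in $\C\setminus\Sigma$. The Abel map
\begin{equation}\label{abel}
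\mathcal A_j=\pi\sum_l\sigma_l\,[W_j(\mu_l)-W_j(E_l^-)]\pmod{2\pi}
\end{equation}
is a homeomorphism onto $\T^g$, depends continuously on the band edges, and is affine in $(x,t)$. Thus
\[
q=F(\alpha+\kappa x+\zeta t),\qquad F\in C^\infty(\T^g),
\]
where $\kappa_j$ is twice the rotation number in the $j$th gap. The profile $f_\beta(x)=F(\beta+\kappa x)$ determines $\beta\in\T^g$.

The polynomial $\Pi(z)=\prod_j(z-\mu_j)$ is smooth in the phases. It satisfies $\Pi_t=(2q+4z)\Pi_x-2q_x\Pi$ and
\begin{equation}\label{R}
\tfrac12\Pi\Pi_{xx}-\tfrac14\Pi_x^2-(q-z)\Pi^2=R(z):=(z-E_0)\prod_j(z-E_j^-)(z-E_j^+).
\end{equation}
Conversely, a monic solution of (\ref{R}) that has one zero in each closed gap at some $x$ identifies $q$ as a finite-gap potential.

If $E_0\ge0$, fix a sign and put, for $c\ge0$,
\begin{equation}\label{U}
U_c=\frac{y_x}{y}-\frac{\lambda}{y^2},\qquad y=|\Pi(-c)|^{1/2}>0,\qquad \lambda=\pm\sqrt{-R(-c)} .
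\end{equation}
By (\ref{R}), $U_c^2+\partial_xU_c=q+c$. The functions $U(\alpha+\kappa x+\zeta t)$ with $U=U_0$ are the finite-gap solutions of the negative mKdV equation.

Let $V$ stand for $F$ or $U$, according to the equation, and put $v_\beta(x)=V(\beta+\kappa x)$. Let $\omega\in\R^d$ have rationally independent components, with $\kappa=L\omega$ for an integer matrix $L$. We consider the initial data
\begin{equation}\label{data}
v(x,0)=v_\alpha(x)+P(\omega x),\qquad P:\T^d\to\R .
\end{equation}
The vector $\omega$ may contain frequencies that are absent from the wave. It is \emph{Diophantine} if, for some $0<c_0\le1\le\tau$,
\begin{equation}\label{DC}
|n\cdot\omega|\ge c_0|n|^{-\tau}\qquad(n\in\Z^d\setminus\{0\}).
\end{equation}

\begin{theorem}
For both equations the following hold.

\smallskip\noindent
{\rm(a)} Assume (\ref{DC}), and take integers $r\ge3$ and $s\ge50\tau+20r+11d+7$. For every $\varepsilon>0$ there is $\delta>0$ such that, if $\|P\|_{C^s(\T^d)}<\delta$, the solution with data (\ref{data}) is global and
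\begin{equation}\label{shadow}
\sup_{t\in\R}\big\|v(\cdot,t)-V(\alpha+\kappa\,\cdot+\zeta't)\big\|_{C^r(\R)}<\varepsilon
\end{equation}
for some constant vector $\zeta'$ with $|\zeta'-\zeta|<\varepsilon$.

\smallskip\noindent
{\rm(b)} There is $\varepsilon_0>0$, depending only on the wave, with the following property. If $s\ge1$ is an integer and
\[
\inf_{n\ne0}|n|^{6s}|n\cdot\omega|=0,
\]
then there are smooth $P$, arbitrarily small in $C^s(\T^d)$, for which no solution stays within $C^5(\R)$-distance $\varepsilon_0$ of $\{v_\beta:\beta\in\T^g\}$ for all $t\ge0$.
\end{theorem}

Call the wave \emph{stable} if, for every $\varepsilon>0$, all $P$ in some neighbourhood of $0$ in $C^\infty(\T^d)$ give solutions that stay $\varepsilon$-close to $\{v_\beta\}$ in $C^5(\R)$. If $\omega$ is not Diophantine, (b) applies for every $s$. Hence \emph{the wave is stable if and only if $\omega$ is Diophantine}.

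\subsection{The $\sn\cdot\sn$ lattice}

Let $k\ne m$ in $(0,1)$ be the squared elliptic moduli, and let $a,c>0$ satisfy $a^2\sqrt k=c^2\sqrt m=:D$. Put $A=a^2(1+k)$ and $B=c^2(1+m)$, so that $A\neq B$. The solution of \cite{KKSH} is $u=W_x$, where
\begin{gather*}
W=-2\tanh^{-1}\phi,\quad \phi=\xi\eta,\quad \xi=k^{1/4}\sn(aX,k),\quad \eta=m^{1/4}\sn(cY,m),\\
X=x+(A+3B)t+X_0,\qquad Y=x+(3A+B)t+Y_0 .
\end{gather*}
We check that it has the form (\ref{U}). From $\xi_X^2=D(1+\xi^4)-A\xi^2$ we get
\[
W_{XX}=-\frac{2\phi\,[2D(\xi^2+\eta^2)-A(1+\phi^2)]}{(1-\phi^2)^2},
\]
and similarly for $W_{YY}$ with $B$ in place of $A$. Hence $W_{XX}-W_{YY}=\frac12(B-A)\sinh2W$, which is Lamb's separation \cite{Lamb} for the sinh-Gordon equation. Since $\partial_t-2(A+B)\partial_x=(B-A)(\partial_X-\partial_Y)$, this reads
\[
u_t-2(A+B)u_x=\tfrac12(A-B)^2\sinh 2W .
\]
Applying $2u+\partial_x$ gives $q_t-2(A+B)q_x=\frac12(A-B)^2(e^{2W})_x$. Together with KdV and $(e^W)_{xx}=qe^W$, this shows that
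\[
\Pi=z^2+\tfrac12(q-A-B)z+\tfrac1{16}(A-B)^2e^{2W}
\]
solves $\Pi_{xxx}=4(q-z)\Pi_x+2q_x\Pi$. The left side of (\ref{R}) is therefore independent of $x$.

On the line $X=Y=x$ we have $W=-2Dx^2+\frac13D(A+B)x^4+O(x^6)$. Evaluation at $x=0$ gives $\Pi=\Pi_+$ and $R=z\Pi_+\Pi_-$, where
\[
\Pi_\pm=z^2-\big(\tfrac12(A+B)\pm2D\big)z+\tfrac1{16}(A-B)^2 .
\]
The four nonzero band edges are thus
\[
\tfrac14\big[a(1+\epsilon\sqrt k)\pm c(1+\epsilon\sqrt m)\big]^2,\qquad \epsilon=\pm1 .
\]
They are positive and distinct, and the zeros of $\Pi_+$ lie outside those of $\Pi_-$, because the two pairs have the same product and $\Pi_+$ has the larger sum. So $\Pi_+$ has one zero in each closed gap, $q$ is a two-gap solution with $E_0=0$, and $u=U$. Other values of $X_0,Y_0$ give space-time translates, since $A\ne B$.

The wavenumbers of the two factors are $\omega_1=\pi a/2K(k)$ and $\omega_2=\pi c/2K(m)$, with $K$ the complete elliptic integral. Their ratio is
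\[
\vartheta=(m/k)^{1/4}K(m)/K(k).
\]
The commensurability condition of \cite{KKSH} is $\vartheta\in\mathbb Q$. For irrational $\vartheta$, gap labelling \cite{JM} gives $\kappa=L\omega$ with $\omega=(\omega_1,\omega_2)$. The theorem now yields the following.

\begin{corollary}
If $\vartheta$ is irrational, the lattice and its KdV image are stable under perturbations with wavenumbers $(\omega_1,\omega_2)$ if and only if $\vartheta$ is not a Liouville number. If $\vartheta$ is rational, they are stable under perturbations of any fixed multiple of their period. They remain stable when one incommensurate period is added if and only if its ratio to their own period is not a Liouville number.
\end{corollary}

\section{Stable Solutions of the KdV Equation}

Assume (\ref{DC}). Put $Q_0(\theta)=F(\alpha+L\theta)$ and $Q=Q_0+P$. Let $\Sigma_P$ be the common spectrum of the operators $-\partial_x^2+Q(\theta+\omega x)$. We use the following standard facts about $\Sigma_P$, the Lyapunov exponent $\gamma$ and the rotation number $\rho$ \cite{JM,Johnson,PF}.
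\begin{itemize}
\item $\Sigma_P$ has no isolated points. A real $E$ lies outside it exactly when the eigenvalue equation is uniformly hyperbolic.
\item $\gamma\ge0$ is upper semicontinuous in $(z,Q)$, harmonic off $\Sigma_P$, and increasing in $|\Im z|$. Also $\gamma(z)=\Re\sqrt{-z}+O(|z|^{-1/2})$.
\item $\rho$ is the boundary value of a harmonic conjugate of $-\gamma$. It is continuous in $(E,Q)$, vanishes below $\Sigma_P$, and equals $\sqrt E+O(1)$ for large $E$. On each gap it equals $n\cdot\omega/2$, with different labels $n\in\Z^d$ for different gaps.
\end{itemize}

\subsection{The perturbed spectrum}

Write $\langle n\rangle=1+|n|$, $\|G\|_s=\sum_n\langle n\rangle^s\|\hat G(n)\|$ and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Fix $p=10\tau+4r+2d+1$. The assumption on $s$ gives $\|P\|_{5p}\lesssim\|P\|_{C^{s-1}}$.

\begin{lemma}\label{kam}
For each $b>0$ there are $\eta,C>0$ with the following property. Let $M\in sl(2,\R)$ and $\mathcal V:\T^d\to sl(2,\R)$ satisfy $\|M+M^T\|\le b$ and $\|\mathcal V\|_{5p}\le\eta$. If
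\[
Y'=\big(M+\mathcal V(\theta+\omega x)\big)Y
\]
has Lyapunov exponent $\gamma>0$, then it is uniformly hyperbolic, and its rotation number is $n\cdot\omega/2$ for some $n\in\Z^d$ with $\gamma\le C\langle n\rangle^{-p/2}$.
\end{lemma}

\begin{proof}
We use two facts about matrices $M\in sl(2,\R)$ with bounded symmetric part. First, if the eigenvalues are $\pm i\varrho$ with $\varrho$ real and nonzero, then $S^{-1}MS=\varrho J$ for a suitable sign of $\varrho$, with $S\in SL(2,\R)$ and $\|S\|^2\lesssim1+1/|\varrho|$. Second, if $\nu$ is real and all eigenvalues of $i\nu-\ad M$ have modulus at least $1/K$, $K\geq1$, then the inverse has norm $\lesssim K^3$. This follows from Cramer's rule for bounded $M$, and from the first fact for large $M$.

Take $N_0$ large, $N_{i+1}=N_i^{3/2}$ and $\eta=N_0^{-p}$. We conjugate the system successively to $M_i+\mathcal V_i$ with
\begin{equation}\label{ind}
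\|M_i+M_i^T\|\le b+1,\qquad \|\mathcal V_i\|_0\le N_i^{-p},\qquad\|\mathcal V_i\|_{5p}\le N_i^{3p}.
\end{equation}
Drop the index and put $K=2(2N)^\tau/c_0$. Then $|n\cdot\omega|\ge2/K$ for $0<|n|\le2N$.

Suppose that $M$ is conjugate to $\varrho J$ with $|2\varrho-n\cdot\omega|<1/K$ for some $0<|n|\le N$. Then $|\varrho|\ge1/(2K)$, and we conjugate by $S\exp(\frac12(n\cdot\theta)J)$. This replaces $M$ by $\tilde M=(\varrho-n\cdot\omega/2)J$, shifts the Fourier modes of the perturbation by $0$ or $\pm n$, and shifts the rotation number by $n\cdot\omega/2$. If there is no such $n$, put $\tilde M=M$.

In either case, let $G$ and $H$ be the images of the parts of $\mathcal V$ with modes of size $\le N$ and $>N$. Then
\[
\|G\|_0\lesssim KN^{-p},\quad\|G\|_{5p}\lesssim KN^{4p},\quad
\|H\|_0\lesssim KN^{-2p},\quad\|H\|_{5p}\lesssim KN^{3p}.
\]
For every nonzero mode $n'$ of $G$, the eigenvalues of $in'\cdot\omega-\ad\tilde M$ have modulus at least $1/K$. So the equation
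\[
\omega\cdot\partial_\theta Z-[\tilde M,Z]=G-\hat G(0)
\]
has a real solution with $\|Z\|_0\lesssim K^4N^{-p}$ and $\|Z\|_{5p}\lesssim K^4N^{4p}$. Conjugation by $e^Z$ gives the new constant $\tilde M+\hat G(0)$ and the new perturbation
\[
\mathcal V_+=(T_1-1)G-\int_0^1(T_y-1)\big(G-\hat G(0)\big)\,dy+T_1H,
\qquad T_yG:=e^{-yZ}Ge^{yZ}.
\]
The product estimate $\|G_1G_2\|_s\lesssim\|G_1\|_s\|G_2\|_0+\|G_1\|_0\|G_2\|_s$ yields
\[
\|\mathcal V_+\|_0\lesssim K^5N^{-2p},\qquad \|\mathcal V_+\|_{5p}\lesssim KN^{4p}.
\]
Since $K\lesssim N^\tau$ and $p>10\tau$, the last two bounds in (\ref{ind}) are reproduced for large $N_0$. The symmetric part grows by $O(KN^{-p})$ per step, and these increments have a small sum.

Let $\pm\chi_i$ be the eigenvalues of $M_i$. Unitary triangularization leaves an off-diagonal entry of size at most $b+1$. A diagonal rescaling then gives $\gamma\le|\Re\chi_i|+O(N_i^{-p/2})$.

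Fix $C_1$ large and take the first $i$ with $\gamma>C_1N_i^{-p/2}$. Then $\chi_i$ is real and $|\chi_i|\ge\frac12C_1N_i^{-p/2}$. In an eigenbasis of $M_i$ the perturbation is $O(N_i^{-p}/|\chi_i|)\ll|\chi_i|$. The system therefore has invariant cones, so it is uniformly hyperbolic with rotation number zero.

The original rotation number is thus $n\cdot\omega/2$ with $|n|\le N_0+\dots+N_{i-1}$. If $i\ge1$, then $|n|\le2N_{i-1}$ and $\gamma\le C_1N_{i-1}^{-p/2}$. If $i=0$, then $n=0$ and $\gamma\lesssim1$.
\end{proof}

Let $\Sigma'=[b_0,\infty)\setminus\bigcup_l(a_l,b_l)$ be either $\Sigma_P$ or a finite-gap set near $\Sigma$. Number its gaps so that the $j$th contains the midpoint $e_j$ of $(E_j^-,E_j^+)$ for $j\le g$, and call the others \emph{small}. Let $h_l$ be the maximum on the $l$th gap of the Lyapunov exponent belonging to $\Sigma'$. Define
\[
\Delta(\Sigma')=|b_0-E_0|+\sum_{j\le g}\big(|a_j-E_j^-|+|b_j-E_j^+|\big)+\sum_{l>g}(1+|b_l|)^rh_l .
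\]

\begin{lemma}\label{spec}
If $\|P\|_{5p}$ is small, then $\gamma=0$ on $\Sigma_P$. Moreover, $\Delta(\Sigma_P)\to0$ as $\|P\|_{5p}\to0$.
\end{lemma}

\begin{proof}
For large $E$, the vector $(E^{1/4}\psi,E^{-1/4}\psi')$ solves a system with $M=\sqrt EJ$ and $\mathcal V=O(E^{-1/2})$. Lemma \ref{kam} applies there.

Next we reduce the unperturbed system to a constant one at each $E_*\in\Sigma$. Write $\Pi=\Pi(E_*)$ and $R=R(E_*)\ge0$.

If $R>0$, then $\Pi$ never vanishes, by (\ref{R}), and $|\Pi|^{1/2}\exp(\pm i\sqrt R\int dx/|\Pi|)$ are solutions. By (\ref{DC}) the integral is a linear function of $x$ plus a smooth function on $\T^d$. This gives the reduction.

If $R=0$, the matrix
\[
\begin{pmatrix}\Pi&\Pi_x/2\\ \Pi_x/2&\Pi_{xx}/2-(Q_0-E_*)\Pi\end{pmatrix}
\]
has determinant zero. It vanishes nowhere, since it solves a linear equation along dense orbits and $\Pi\not\equiv0$. It therefore equals $\pm YY^T$, where $Y\neq0$ is smooth, is $2\pi$-periodic up to sign, and solves the system. A unimodular frame with first column $Y$ makes the system strictly upper triangular. By (\ref{DC}) a further shear makes it constant.

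In both cases the conjugacy shifts $\rho$ by an element of $\frac12\omega\cdot\Z^d$. Treating $P-(E-E_*)$ as the perturbation, we can apply Lemma \ref{kam} for $E$ near $E_*$ and small $P$. By compactness, finitely many such neighbourhoods and the high-energy region cover a fixed neighbourhood of $\Sigma$.

The Hausdorff distance from $\Sigma_P$ to $\Sigma$ is at most $\|P\|_\infty$. So this neighbourhood contains $\Sigma_P$ and all its small gaps, and the first two terms of $\Delta$ tend to zero. On $\Sigma_P$ there is no uniform hyperbolicity, hence $\gamma=0$.

A small gap with label $n$ has $h_l\lesssim\langle n\rangle^{-p/2}$ and $1+|b_l|\lesssim\langle n\rangle^2$, uniformly in $P$. For fixed $n$, $h_l\to0$ as $P\to0$, because $\gamma$ is upper semicontinuous and vanishes on $\Sigma$ when $P=0$. Since $p/2>2r+d$, dominated convergence finishes the proof.
\end{proof}

In particular $\gamma$ is continuous. We record two consequences of the maximum principle. First, let $\Sigma''$ be a finite-gap set obtained by filling some gaps of $\Sigma'$. The difference of the two exponents is harmonic off $\Sigma''$ and vanishes at infinity, so
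\begin{equation}\label{fill}
0\le\gamma'-\gamma''\le\sup\{h_l:\text{the $l$th gap is filled}\}.
\end{equation}

Second, as in \cite{MO}, compare $\gamma'(b_0+w^2)$ with $|\Im\sqrt{(w-a)(w-b)}|$ on $(\C\setminus\R)\cup(a,b)$, where $a=\sqrt{a_l-b_0}$ and $b=\sqrt{b_l-b_0}$. Their difference is harmonic, nonnegative on the boundary, and zero at infinity. Thus
\begin{equation}\label{len}
\gamma'(b_0+w^2)\ge\sqrt{(w-a)(b-w)}\quad(a<w<b),\qquad b_l-a_l\le4h_l\sqrt{b_l-b_0}.
\end{equation}

\subsection{Solutions with many small gaps}

\begin{lemma}\label{fg}
Let $q$ be a finite-gap solution with spectrum $\Sigma'$, and let $\beta+\kappa'x+\zeta't$ be the first $g$ components of its Abel map. As $\Delta=\Delta(\Sigma')\to0$,
\[
\sup_t\|q(\cdot,t)\|_{C^{r+1}}=O(1),\qquad
\sup_{x,t}|q-F(\beta+\kappa'x+\zeta't)|\to0,\qquad(\kappa',\zeta')\to(\kappa,\zeta),
\]
uniformly in the divisor and in the number of gaps.
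\end{lemma}

\begin{proof}
By (\ref{len}), the sums $b_0^i+\sum_l(a_l^i+b_l^i-2\mu_l^i)$ are bounded for $i\le r$. By the higher trace formulas \cite{GH}, the $i$th sum is a nonzero multiple of $\partial_x^{2i-2}q$ plus a universal polynomial in derivatives of order at most $2i-4$. Induction and interpolation bound $q$ in $C^{2r-2}\subset C^{r+1}$.

Fix $j\le g$. By (\ref{len}) and monotonicity in $|\Im z|$, we have $\gamma'\ge c>0$ on the line $\Re z=e_j$. The maximum principle on each side of this line gives
\[
W_j\le\gamma'/c\quad(\Re z<e_j),\qquad 1-W_j\le\gamma'/c\quad(\Re z>e_j).
\]
So the $l$th small gap contributes $O(h_l)$ to (\ref{abel}), and all small gaps together contribute $O(\Delta)$.

Let $\Sigma^\flat$ be the $g$-gap set obtained by filling all the small gaps, and mark its objects by $\flat$. The same bounds give $W_j-W_j^\flat=O(\Delta)$ on $\Sigma^\flat$, hence everywhere. Therefore $\beta+\kappa'x+\zeta't$ is within $O(\Delta)$ of the $\Sigma^\flat$-Abel map of $(\mu_j,\sigma_j)_{j\le g}$. By (\ref{len}), the small gaps also contribute $O(\Delta)$ to (\ref{trace}). Hence
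\[
q=F^\flat\big(\beta+\kappa'x+\zeta't+O(\Delta)\big)+O(\Delta).
\]
The edges of $\Sigma^\flat$ tend to those of $\Sigma$, so $F^\flat\to F$ uniformly. This proves the second assertion.

By (\ref{fill}), $\gamma'$ tends locally uniformly to the exponent of $\Sigma$. The harmonic conjugates then converge at each $e_j$, so $\kappa'\to\kappa$.

For $\zeta'$, note that every $\beta\in\T^g$ occurs with the same $\kappa',\zeta'$, and that $q_t$ is uniformly bounded. Suppose $|\zeta'|\to\infty$ along a sequence. Comparing the times $0$ and $1/|\zeta'|$ gives a unit vector $e$ with $F(\beta+e)=F(\beta)$ for all $\beta$. This is impossible, since $f_\beta$ determines $\beta$. So $\zeta'$ is bounded. For any limit point $\zeta^*$, the function $F(\beta+\kappa x+\zeta^*t)$ is a limit of solutions and so solves KdV. Hence $(\zeta^*-\zeta)\cdot\nabla F\equiv0$, and the same injectivity forces $\zeta^*=\zeta$.
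\end{proof}

\subsection{Passage to infinitely many gaps}

Let $\psi_\pm$ be the Weyl solutions for the potential $q^\theta(x)=Q(\theta+\omega x)$. The functions $m_\pm=\pm\psi_\pm'(0)/\psi_\pm(0)$ are Herglotz functions; let $\nu_\pm$ be their measures. Since $\gamma=0$ on $\Sigma_P$, Kotani's theorem \cite{Kotani} gives
\begin{equation}\label{refl}
m_+(E+i0)=-\overline{m_-(E+i0)},\qquad\Im m_\pm(E+i0)>0,
\end{equation}
for almost every $\theta$ and almost every $E\in\Sigma_P$.

We claim that, for almost every $\theta$, the measures $\nu_\pm$ have no singular part on $\Sigma_P$. Their $\theta$-average is $\pi^{-1}\rho(E)\,dE$ \cite{JM}. Where (\ref{refl}) holds, $\Im m_\pm(E+i0)$ is the speed at which the argument of a complex solution turns. By the ergodic theorem its average is $\rho(E)$. The absolutely continuous parts thus exhaust the averaged measure on $\Sigma_P$, which proves the claim.

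Fix such a $\theta$. By (\ref{refl}) and the finiteness of the total gap length, the diagonal Green function has the product form \cite{Craig}
\[
G=-\frac1{m_++m_-}=\frac1{2\sqrt{b_0-z}}\prod_l\frac{\mu_l-z}{\sqrt{(a_l-z)(b_l-z)}},\qquad\mu_l\in[a_l,b_l].
\]
The measure $\nu_++\nu_-$ consists of an absolutely continuous part $\nu_{ac}$ and of masses $w_l$ at those $\mu_l$ that are interior to their gaps. Each such $\mu_l$ is a pole of exactly one of $m_\pm$, since it is not an eigenvalue on the line. This defines $\sigma_l$, and
\begin{equation}\label{nu}
\nu_\pm=\tfrac12\nu_{ac}+\sum_{\sigma_l=\pm1}w_l\,\delta_{\mu_l}.
\end{equation}

Let $\Sigma_N$ retain only the first $N\geq g$ gaps. Let $q_N$ be the finite-gap solution with spectrum $\Sigma_N$ and divisor $(\mu_l,\sigma_l)_{l\le N}$ at $x=t=0$. By (\ref{fill}), $\Delta(\Sigma_N)\le\Delta(\Sigma_P)$. By Lemma \ref{fg}, a subsequence of $q_N$ converges locally uniformly to a global classical solution $q$ with bounded derivatives.

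We show that $q(\cdot,0)=q^\theta$. Let $\tilde\nu_\pm$ be the measures of $q(\cdot,0)$; they are the weak limits of those of $q_N(\cdot,0)$. Since $G_N\to G$ off the real axis, $\tilde\nu_++\tilde\nu_-=\nu_++\nu_-$. Each residue $w_l^N$ tends to $w_l$.

The function $\log(G/G_N)$ is the Cauchy transform of a function equal to $\pm\frac12$ on the gaps $l>N$ and zero elsewhere. Its boundary values tend to zero in $L^2$. Along a subsequence, the absolutely continuous densities therefore converge almost everywhere on $\Sigma_P$.

Formula (\ref{nu}) holds for each $q_N$, so Fatou's lemma gives $\tilde\nu_\pm\ge\nu_\pm$. As the sums agree, $\tilde\nu_\pm=\nu_\pm$. The spectral measure determines a half-line potential (Borg--Marchenko), so $q(\cdot,0)=q^\theta$.

It remains to identify the phases. By (\ref{fill}), the $j$th wavenumber of $q_N$ tends to $2\rho(e_j)$ for $j\le g$. Along the path $Q_0+yP$, $0\le y\le1$, the point $e_j$ stays in a gap. So $2\rho(e_j)$ varies continuously in the countable set $\omega\cdot\Z^d$, and equals $\kappa_j$ \emph{exactly}. Passing to the limit in Lemmas \ref{spec} and \ref{fg} gives $\beta$ and $\zeta'$ with
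\[
\sup_{x,t}|q-F(\beta+\kappa x+\zeta't)|+|\zeta'-\zeta|=o(1)\qquad\text{as }\|P\|_{5p}\to0 .
\]

All bounds are independent of $\theta$. A further limit along admissible phases $\theta\to0$ gives the same conclusion for the data (\ref{data}). At $t=0$ it shows that $f_\beta-f_\alpha$ is uniformly $o(1)$. By injectivity and compactness $\beta\to\alpha$, so $\beta$ may be replaced by $\alpha$. Interpolation with the uniform bound on $r+1$ derivatives yields (\ref{shadow}). This proves (a) for KdV.

\section{Unstable Solutions of the KdV Equation}

Raising a KdV wave by a constant $c$ changes its velocity by $-6c$. A very small $n\cdot\omega$ lets us raise the wave on some long intervals and leave it unchanged on others. We must show that these intervals evolve independently for a time of order $1/c$. Gronwall's inequality loses a factor exponential in time, so we use the Lax pair. A locality estimate for much smoother data, proved by a different method, appears in \cite{Wang}.

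\begin{lemma}\label{loc}
Let $q_1,q_2$ solve KdV for $0\le t\le T$, where $T\ge1$, with $\|q_i(\cdot,t)\|_{C^4}\le b$. If their initial data agree for $|x|\le\ell$, then
\[
|q_1(0,T)-q_2(0,T)|\le C(b)\,(T^3/\ell)^{1/6}.
\]
\end{lemma}

\begin{proof}
Put $K=(\ell/30T)^{1/2}$. We may assume that $T/K$ is small. Let $\Phi_i(x,t;z)$ be the fundamental matrix of (\ref{lax}) for $(\psi,\psi_x)$, with $\Phi_i(0,0;z)=I$. It is entire in $z$. Take $z=k^2$ with $|k|=K$.

For $q=q_i$, define $\varphi$ by $\varphi_x=q$, $\varphi_t=3q^2-q_{xx}$ and $\varphi(0,0)=0$. Set
\[
S=kx+4k^3t-\frac{\varphi}{2k},\qquad y_\pm=\Big(1+\frac q{4k^2}\Big)e^{\pm iS}.
\]
Then
\begin{gather*}
\frac{\partial_xy_\pm}{y_\pm}=\pm i\Big(k-\frac q{2k}\Big)+\frac{q_x}{4k^2}+O(K^{-4}),\\
\frac{\partial_ty_\pm}{y_\pm}=\pm4ik^3+O(K^{-1}).
\end{gather*}
Substitute these into the two equations (\ref{lax}) and into the $x$-derivative of the second,
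\[
\psi_{xt}=[(2q+4z)(q-z)-q_{xx}]\psi+q_x\psi_x .
\]
The residuals, divided by $y_\pm$, are $O(K^{-2})$, $O(K^{-1})$ and $O(1)$, respectively.

The Wronskian matrix of $y_\pm$ is $\diag(1,k)\,\mathcal Be^{iS\sigma_3}$, where $\sigma_3=\diag(1,-1)$ and $\mathcal B=\left(\begin{smallmatrix}1&1\\i&-i\end{smallmatrix}\right)+O(K^{-2})$. Writing $\Phi=\diag(1,k)\,\mathcal Be^{iS\sigma_3}\mathcal X$, we obtain
\begin{equation}\label{X}
d\mathcal X=e^{-iS\sigma_3}\big[O(K^{-3})\,dx+O(K^{-1})\,dt\big]e^{iS\sigma_3}\mathcal X .
\end{equation}
On $[-\ell,\ell]\times\{0\}$, both $S$ and $\mathcal X$ are the same for $i=1,2$.

We integrate (\ref{X}) along curves on which $\Im S$ is constant. We have $\Im S=(\Im k)\,\Xi$, where
\[
\Xi=x+4\big(3(\Re k)^2-(\Im k)^2\big)t+\frac{\varphi}{2K^2}.
\]
Here $\frac12\le\Xi_x\le\frac32$ and $|\Xi_t|\le13K^2$. Fix $|x_0|\le1$. The level curve of $\Xi_i$ through $(x_0,T)$ is a graph over $t$ with slope at most $26K^2$. It starts at a point $(x_i,0)$ with $|x_i|\le\ell$.

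Since $\varphi_i(x_0,T)=O(T)$, we have $S_1-S_2=O(T/K)$ at $(x_0,T)$, and $|x_1-x_2|=O(T/K^2)$. Join $(x_2,0)$ to $(x_0,T)$ by the second level curve for $i=2$. For $i=1$, use the segment to $(x_1,0)$ followed by the first level curve. On both paths $\Im S_i$ stays within $O(1)$ of $s_0=\Im S_2(x_0,T)$, and the bracket in (\ref{X}) has total size $O(T/K)$. Hence
\[
e^{-s_0\sigma_3}\mathcal X_i(x_0,T)=\big(I+O(T/K)\big)\,e^{-s_0\sigma_3}\mathcal X(x_2,0),\qquad i=1,2 .
\]
It follows that, at $(x_0,T)$,
\[
\Phi_1\Phi_2^{-1}=\diag(1,k)\,\big(I+O(T/K)\big)\diag(1,1/k).
\]
The first row of this entire matrix is $(1,0)+O(T/K)$ on the circle $|z|=K^2$. By the maximum principle the same holds at $z=0$.

Let $\psi_2''=q_2(\cdot,T)\psi_2$ with $\psi_2(0)=1$ and $\psi_2'(0)=0$. Applying $\Phi_1\Phi_2^{-1}$ gives a solution of $\psi_1''=q_1(\cdot,T)\psi_1$ with $\psi_1-\psi_2=O(T/K)$ on $[-1,1]$. Both functions are bounded in $C^3[-1,1]$, so their difference is $O((T/K)^{1/3})$ in $C^2$. Evaluating the two equations at $x=0$ proves the lemma.
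\end{proof}

We now prove (b) for KdV. Choose $n_i\neq0$ such that $\delta_i=|n_i\cdot\omega|$ satisfies $\delta_i|n_i|^{6s}\to0$, and put $c_i=\delta_i^{1/6}|n_i|^{-s}$. Then
\begin{equation}\label{ci}
\sqrt{c_i}\,|n_i|^s\to0,\qquad \delta_i/c_i^3\to0 .
\end{equation}
Take $\chi\in C^\infty(\T)$ equal to $0$ on $[-1,1]$ and to $1$ on $[\pi-1,\pi+1]$. Then $P_i(\theta)=c_i\chi(n_i\cdot\theta)\to0$ in $C^s$. The data (\ref{data}) equal $f_\alpha$ for $|x|\le1/\delta_i$, and $f_\alpha+c_i$ for $|x-\pi/\delta_i|\le1/\delta_i$. These two profiles generate the exact solutions
\[
F(\alpha+\kappa x+\zeta t)\qquad\text{and}\qquad F\big(\alpha+\kappa(x+6c_it)+\zeta t\big)+c_i .
\]

Fix $t_0>0$ with $\kappa t_0\ne0$ in $\T^g$. Put $T_i=t_0/(6c_i)$ and $\beta_i=\alpha+\zeta T_i$. Suppose that the solutions $q_i$ are uniformly bounded in $C^4$ for $0\le t\le T_i$. Since $T_i^3\delta_i\to0$, Lemma \ref{loc} gives
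\[
q_i(\cdot,T_i)=f_{\beta_i}+o(1)\qquad\text{and}\qquad q_i(\cdot,T_i)=f_{\beta_i+\kappa t_0}+o(1)
\]
on the middle halves of the two intervals, respectively.

By injectivity and compactness,
\[
3\varepsilon_1:=\min_\beta\|f_\beta-f_{\beta+\kappa t_0}\|_\infty>0 .
\]
Long segments of the line $\kappa\R$ become dense in its closure in $\T^g$. So the supremum of $|f_\beta-f_{\beta'}|$ over any interval of length $1/\delta_i$ tends to its supremum over $\R$, uniformly in $\beta,\beta'$. The triangle inequality now gives, for large $i$,
\begin{equation}\label{far}
\inf_\beta\|q_i(\cdot,T_i)-f_\beta\|_\infty>\varepsilon_1 .
\end{equation}
A solution that stays within $\varepsilon_1$ of $\{f_\beta\}$ in $C^5$ would be bounded in $C^4$ and would contradict (\ref{far}). This proves (b) for KdV.

\medskip\noindent\emph{Remark.} For non-Diophantine $\omega$ the instability is visible in the supremum norm itself, if one uses the preprint \cite{Wang}. Its Theorem 1.1 gives global solutions with $\|q(\cdot,t)\|_{C^j}\lesssim(1+|t|)^{j+3}$, uniformly for data in a bounded set of $C_b^\infty(\R)$. Choose $\delta_i\le|n_i|^{-i}$ with $|n_i|\to\infty$, and $c_i=\delta_i^{1/50}$. Then $P_i\to0$ in $C^\infty$. After the KdV scaling by a factor of order $T_i^2$, Lemma \ref{loc} gives the error $O((T_i^{43}\delta_i)^{1/6})\to0$. So (\ref{far}) holds with no boundedness assumption. The theorem does not depend on this remark.

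\section{Return to the Negative mKdV Equation}

The Miura map is not injective, so stability does not transfer automatically. Let $u_0=U(\alpha+\kappa x)+P(\omega x)$ be as in (a). Then $u_0^2+u_0'$ has the form (\ref{data}) for KdV, with a perturbation small in $C^{s-1}$. Section 3 gives a global solution $q$ that is uniformly close to $f=F(\alpha+\kappa x+\zeta't)$.

Extend $\psi(x,0)=\exp\int_0^xu_0$ by the compatible system (\ref{lax}) at $z=0$. The time equation is a transport equation with bounded coefficients, so $\psi$ stays positive. Then $u=\psi_x/\psi$ satisfies
\[
u^2+u_x=q,\qquad u_t=(2qu-q_x)_x=(2u^3-u_{xx})_x .
\]
It is thus a global mKdV solution. It is unique among classical solutions with bounded derivatives, because $q$ is unique and $u_t=2q_xu+2q(q-u^2)-q_{xx}$ is an ordinary differential equation at each $x$.

Take $y$ and $\lambda$ from (\ref{U}) with $c=0$, at the phase $\alpha+\kappa x+\zeta't$. The function $y$ is bounded above and away from zero. Put $w=y^2(u-y_x/y)$, so that $u=U$ corresponds to $w=-\lambda$. By (\ref{R}),
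\[
y^2w_x=\lambda^2-w^2+y^4(q-f).
\]
Let $e=\sup y^4|q-f|$, which tends to zero with $P$. Since $w$ is finite on the whole line, $w^2\le\lambda^2+e$. This settles the case $\lambda=0$, which includes the lattice.

If $\lambda>0$, then $u_0$ has negative mean, so $\psi(\cdot,0)$ is bounded on $x\ge0$. The transport equation preserves this property. If $w>-\sqrt{\lambda^2-e}$ at some point, then $w>\lambda/2$ for all large $x$, and $\psi$ would be unbounded. Hence $w=-\lambda+o(1)$ uniformly. The case $\lambda<0$ is symmetric, using $x\le0$.

So $u-U(\alpha+\kappa x+\zeta't)$ is uniformly small. Its derivatives are controlled through $u_x=q-u^2$. This proves (a).

For (b), formula (\ref{U}) shows that $U_c-U=O(\sqrt c)$ in every $C^s(\T^g)$. By (\ref{ci}),
\[
P_i(\theta)=\chi(n_i\cdot\theta)\,(U_{c_i}-U)(\alpha+L\theta)\to0\qquad\text{in }C^s(\T^d).
\]
The Miura images of the corresponding data equal $f_\alpha$ and $f_\alpha+c_i$ on the two intervals of Sec.~4. If an mKdV solution stayed within $\varepsilon_0\le1$ of $\{v_\beta\}$ in $C^5$, its image would stay within $C\varepsilon_0$ of $\{f_\beta\}$ in $C^4$. For $C\varepsilon_0<\varepsilon_1$ this contradicts (\ref{far}). The theorem is proved.

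\section{Conclusion}

Commensurability is not needed for the stability of the negative mKdV lattice or of any finite-gap KdV wave. What decides stability is the Diophantine condition on the frequencies. Under it, a small perturbation opens additional gaps whose total effect on the phases stays small for all $x$ and $t$. Without it, distant parts of the wave can drift out of phase. For fixed $k$, the ratio $\vartheta$ is analytic and strictly increasing in $m$. The $\sn\cdot\sn$ lattice is therefore stable for almost every $m$, and unstable for a dense set of $m$.

The theorem also shows that the smoothness required of the perturbation grows linearly with the Diophantine exponent, although the constants $1/6$ and $50$ are not claimed to be optimal. We have not obtained an explicit dependence of $\delta$ on $\varepsilon$. The method uses self-adjointness of the Lax operator and does not cover the positive mKdV lattices of \cite{KKSH}.

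\end{document}
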